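\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\ord}{ord}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Unramified towers and Fermat's Last Theorem]{$p$-groups, unramified towers and\\
Fermat's Last Theorem over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

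\begin{abstract}
Let $K$ be an arbitrary totally real field. We prove Fermat's Last Theorem over $K$ for every exponent $n$ having a prime factor $p$ with $B_K<p\le n^{1/3}$, where $B_K$ is effectively computable. As a consequence it holds for all large exponents with at least four prime factors, and three suffice if the exponent is prime to $6$. For a prime exponent $p>B_K$ we do not exclude solutions, but we bound their height effectively. The proofs use no Frey curve. They apply the Hodge index theorem in an infinite unramified tower over the Fermat curve, which we construct using the Golod--Shafarevich inequality.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a totally real number field of degree $d$, and consider the equation
\begin{equation}\label{eqn:Fermat}
a^n+b^n=c^n, \qquad a,b,c\in K.
\end{equation}
We say that \emph{FLT holds over $K$ for the exponent $n$} if $abc=0$ for every solution. Wiles \cite{Wiles} proved this for $K=\Q$ and $n\ge3$. The asymptotic Fermat conjecture predicts that, whatever the field $K$, FLT holds for all large prime exponents. By Faltings' theorem this is the same as saying that it holds for all large exponents $n$.

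The conjecture is known for many fields through the modular method. Freitas and Siksek \cite{FS} treat five-sixths of real quadratic fields, and Freitas and Kraus \cite{FK} have recently reached density one. Freitas, Kraus and Siksek \cite{FKS} use class field theory and $p$-extensions to treat fields in which $2$ is totally ramified, under a condition on the narrow class group. Each of these results restricts $K$, because it proceeds by eliminating the Hilbert newforms that survive level lowering. A solution of $\lambda+\mu=1$ in units of $K$ gives such a newform, and in general this form cannot be eliminated.

Much less is available for an arbitrary $K$. If $m\ge4$ is fixed, then Faltings' theorem gives FLT for all sufficiently large multiples of $m$, as Filaseta \cite{Filaseta} observed over $\Q$. Granville \cite{Granville} and Heath-Brown \cite{HB} deduced FLT for a set of integer exponents of density one, and their argument works over any number field. It gives no rate of decay for the exceptional set, and it says nothing about a sequence of exponents whose least prime factor tends to infinity.

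\subsection*{Composite exponents}
Our main result puts no condition on the field.

\begin{thm}\label{thm:main}
Let $K$ be a totally real field. There is an effectively computable constant $B_K$ such that FLT holds over $K$ for every exponent $n$ that has a prime factor $p$ with
\[
B_K<p\le n^{1/3}.
\]
\end{thm}

\noindent The proof is completed in Section~\ref{sec:main}. The theorem confines possible counterexamples to exponents that are essentially primes or products of two primes.

\begin{cor}\label{cor:main}
Let $K$ be a totally real field. With finitely many exceptions, an exponent $n$ for which FLT fails over $K$ has the form $mp$ or $mpq$, where $m\in\{1,2,3\}$ and $p,q$ are primes with $p\le q<p^2$. In particular:
\begin{enumerate}
\item[(i)] FLT holds over $K$ for all large $n$ with at least four prime factors, counted with multiplicity, and for all large $n$ prime to $6$ with at least three;
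\item[(ii)] FLT fails over $K$ for $O_K(X/\log X)$ exponents $n\le X$.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose $a^n+b^n=1$ with $a,b\in K^\times$. One of $a$, $b$ differs from $\pm1$, so its height is bounded below by a positive constant depending on $K$. If $k\ge4$ divides $n$, then $(a^{n/k},b^{n/k})$ is one of the finitely many $K$-points of the Fermat curve of degree $k$, and so $n$ is bounded in terms of $k$ and $K$. Apply this to $k=4,6,9$ and to the primes $k$ with $5\le k\le B_K$. If $n$ is large, we find that $n=mn'$ with $m\le3$ and with all prime factors of $n'$ greater than $B_K$. If $p$ is the least of them, then $n<p^3$ by Theorem~\ref{thm:main}. This gives the first statement and (i). Part (ii) follows from the estimates of Chebyshev and Mertens.
\end{proof}

\subsection*{Prime exponents}
We do not prove the asymptotic Fermat conjecture itself, since the method does not exclude solutions with prime exponent. It does reduce each large prime exponent to a finite computation. Write $h$ for the absolute logarithmic height.

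\begin{thm}\label{thm:height}
Let $K$ be a totally real field of degree $d$. There are effectively computable constants $B_K$ and $C_d$ such that, if $p>B_K$ is prime and $x^p+y^p=1$ with $x,y\in K$, then
\[
\max\{h(x),h(y)\}\le \exp\bigl(C_d\, p^2\log^2p\bigr).
\]
\end{thm}

\noindent This is an effective form of the Mordell conjecture for these curves, and it is proved in Section~\ref{sec:height}. The closest result known to us is due to Alp\"oge \cite{Alpoge}, who uses modularity to bound the heights of points on certain curves, such as $x^6+4y^3=1$, over totally real fields of odd degree.

\subsection*{An unramified tower}
Let $C$ be the smooth projective curve $X^p+Y^p=1$ and let $O=(0,1)$. Let $\zeta$ be a primitive $p$-th root of unity and put $L=K(\zeta)$. Both theorems rest on the following.

\begin{thm}\label{thm:tower}
Let $K$ be totally real, let $p>B_K$ be prime, and let $P\in C(K)$. Then $C$ has geometrically connected unramified Galois covers over $L$, of arbitrarily large $p$-power degree, in which both $O$ and $P$ split completely.
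\end{thm}

A quantitative version is proved in Section~\ref{sec:tower}. In a cover of degree $N$, a prime modulo which $P$ meets $O$ matches the $N$ points above $P$ with the $N$ points above $O$. The Hodge index theorem bounds the second singular value of the weighted sum of these matchings. It follows that the intersection of $P$ and $O$ is mostly made up of small local contributions (Section~\ref{sec:hodge}). There are only boundedly many of those, so the height of $P$ is bounded. If $P$ comes from a solution with exponent $n$, then every non-zero contribution away from $p$ and $\infty$ has multiplicity at least $n/p$, and a second application of the argument gives a contradiction.

Several of the ingredients are borrowed. Towers of curves with a split rational point were studied by Frey, Kani and V\"olklein \cite{FKV}. The comparison between the growth of a Galois group and that of the fundamental group of $\PP^1\setminus\{0,1,\infty\}$ is in the spirit of Kim \cite{Kim}. Applying the Hodge index theorem to Green functions of discs in a cover is the technique of Bost \cite{Bost}. Bounding heights by means of a cover with more rational points at infinity than there are relevant primes is the principle of Runge's method. The functions used in Section~\ref{sec:main} come from Kummer's work on Fermat's equation.

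\subsection*{Notation}
Throughout, $p$ is an odd prime, $G_k$ is the absolute Galois group of a field $k$, and $\omega$ is the mod $p$ cyclotomic character. The phrase ``$p$ is large'' means that $p$ exceeds an effectively computable constant depending on $K$. In particular it implies that $p>d$ and that $p$ is unramified in $K$. For a place $v$ of a number field $k$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$. We put $n_v=[k_v:\Q_v]/[k:\Q]$, and write $\C_v$ for a completed algebraic closure of $k_v$. Generation in a profinite group is always meant topologically.

\section{$p$-groups and $p$-extensions}\label{sec:groups}

Let $\Phi$ be a free pro-$p$ group with a finite basis $\cB$, and give each $b\in\cB$ a positive integer weight $w(b)$. The algebra $\F_p[[\Phi]]$ consists of the power series in the non-commuting variables $b-1$. The \emph{weight} of $g\in\Phi$ is the least total weight of a monomial occurring in $g-1$. We use the Golod--Shafarevich theorem in its weighted form; see \cite{Ershov}.

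\begin{thm}\label{thm:GS}
Let $r_1,\dots,r_s\in\Phi$ have weights at least $\rho_1,\dots,\rho_s$. Suppose that
\[
1-\sum_{b\in\cB}t^{w(b)}+\sum_{i}t^{\rho_i}<0
\]
for some $0<t<1$. Then the pro-$p$ group $\langle\cB\mid r_1,\dots,r_s\rangle$ is infinite.
\end{thm}

Let $F$ be the pro-$p$ geometric fundamental group of $\PP^1\setminus\{0,1,\infty\}$, with coordinate $T$ and with the standard tangential base point at $T=0$. It is free on loops $\gamma_0,\gamma_1$. The group $G_\Q$ acts on $F$, the action is unramified outside $p$, and
\begin{equation}\label{eqn:action}
\sigma(\gamma_0)=\gamma_0^{\chi(\sigma)},\qquad
\sigma(\gamma_1)=f_\sigma^{-1}\gamma_1^{\chi(\sigma)}f_\sigma,\qquad f_\sigma\in[F,F],
\end{equation}
where $\chi$ is the $p$-adic cyclotomic character \cite{Ihara}. Let $\iota\in\Aut(F)$ be the image of a complex conjugation.

Let $\ga$ be the augmentation ideal of $\F_p[[F]]$ and put $F_w=\{g: g-1\in\ga^w\}$. This is the Zassenhaus filtration. The group $F_w/F_{w+1}$ is elementary abelian and central in $F/F_{w+1}$. The sum $\cL=\bigoplus_w F_w/F_{w+1}$ is the free restricted Lie algebra on two generators, and its restricted enveloping algebra is $\bigoplus_w\ga^w/\ga^{w+1}$. The group $G_\Q$ acts on $F_w/F_{w+1}$ through $\omega^w$.

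\begin{lem}\label{lem:basis}
The free pro-$p$ group $F_2$ has a weighted basis $\cB$ with the following properties.
\begin{enumerate}
\item[(i)] If $b\in\cB$ has weight $w$, then $b\in F_w$ and $\iota(b)=b^{(-1)^w}$.
\item[(ii)] For $w\ge2$, every element of $F_w$ has weight at least $w$.
\item[(iii)] The number $g_w$ of basis elements of weight $w$ equals $w-1$ if $w<p$, and is always at most $2w$.
\end{enumerate}
\end{lem}
\begin{proof}
By Witt's theorem \cite{Witt}, the graded subalgebra $\cL_{\ge2}$ is a free restricted Lie algebra on homogeneous generators, say $g_w$ of them in degree $w$. Its enveloping algebra is therefore a free associative algebra. By the Poincar\'e--Birkhoff--Witt theorem it embeds in $\bigoplus\ga^w/\ga^{w+1}$, and comparing Hilbert series gives
\[
1-\sum_w g_wt^w=(1-2t)(1+t+\cdots+t^{p-1})^2 .
\]
This proves (iii).

Lift a generator of degree $w$ to $b\in F_w$. If $w$ is odd, replace $b$ by $b\,\iota(b)^{-1}$. This doubles the leading term, and the new element is inverted by $\iota$. If $w$ is even, then $u=b^{-1}\iota(b)$ lies in $F_{w+1}$ and is inverted by $\iota$, and we replace $b$ by the $\iota$-invariant element $bu^{1/2}$. The resulting set $\cB$ generates $F_2$ and satisfies (i). The monomials in the elements $b-1$ have linearly independent leading terms in $\bigoplus\ga^w/\ga^{w+1}$. Hence $\cB$ is a basis, and the weight of $g\in F_2$ is the $\ga$-adic order of $g-1$. This proves (ii).
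\end{proof}

For a number field $k$, put $e_k(w)=\dim H^1(\OO_k[1/p],\F_p(w))$. Consider the Galois group of the largest elementary abelian $p$-extension of $k(\zeta)$ unramified outside $p$. By inflation--restriction, $e_k(w)$ is the dimension of its $\omega^w$-eigenspace.

\begin{lem}\label{lem:cohom}
\begin{enumerate}
\item[(a)] Fix $w\ge2$. For all sufficiently large $p$, we have $e_\Q(w)=1$ if $w$ is odd and $e_\Q(w)=0$ if $w$ is even.
\item[(b)] Let $K$ be totally real and let $w\ge2$ be even. There is a computable positive integer $Z_w$, independent of $p$, such that $e_K(w)\le\ord_p(Z_w)$ and $\log Z_w\ll_K w^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $p>w+1$, the group $H^2(\Z[1/p],\F_p(w))$ is a quotient of $K_{2w-2}(\Z)$, by Soul\'e \cite{Soule}. The latter is finite, by theorems of Quillen and Borel. So $H^2$ vanishes for large $p$, and Tate's Euler characteristic formula gives (a). An explicit threshold for odd $w$ is in \cite{Soule2}, and one for even $w$ follows from (b).

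For (b), let $N_w$ be the order of $H^0(K,\Q/\Z(w))$. The number $N_w\zeta_K(1-w)$ is a non-zero integer \cite{DR}. By Wiles \cite[Theorem 1.6]{WilesIw}, its $p$-part is the order of $H^1(\OO_K[1/p],\Q_p/\Z_p(w))$. The cohomology sequence for multiplication by $p$ shows that we may take $Z_w=N_w^2\,|\zeta_K(1-w)|$. The group $(\Z/N_w\Z)^\times$ is killed by $dw$, so $N_w$ divides $(2^{dw}-1)(3^{dw}-1)$. The functional equation of $\zeta_K$ now bounds $Z_w$.
\end{proof}

\begin{lem}\label{lem:gens}
Let $H$ be the Galois group of a pro-$p$ extension of $k(\zeta)$ that is unramified outside $p$ and Galois over $k$. Let $H=H_1\supseteq H_2\supseteq\cdots$ be closed subgroups, stable under conjugation by $G_k$, with trivial intersection. Suppose $H_w/H_{w+1}$ is elementary abelian and $G_k$ acts on it through $\omega^w$. Then $H$ has a finite generating set $\bigcup_w S_w$ with
\[
S_w\subseteq H_w,\qquad \#S_w\le\min\{e_k(w),\ \dim H_w/H_{w+1}\}.
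\]
If $k=\Q$, we may arrange that a given complex conjugation inverts the elements of $S_w$ for all odd $w$.
\end{lem}
\begin{proof}
The Frattini quotient $V$ of $H$ is finite. Let $V_w$ be the image of $H_w$ in $V$, so that $V_w=0$ for large $w$. Choose $S_w\subseteq H_w$ lifting a basis of $V_w/V_{w+1}$. These sets generate $H$ by Burnside's basis theorem. The space $V_w/V_{w+1}$ is a quotient of $H_w/H_{w+1}$ and a subquotient of the $\omega^w$-eigenspace of $V$, which gives the bound. For the last statement, let $c$ be the complex conjugation and replace $\sigma\in S_w$ by $\sigma c\sigma^{-1}c$. This doubles its class in $V_w/V_{w+1}$.
\end{proof}

Let $I$ be the image of $G_{\Q(\zeta)}$ in $\Aut(F)$. It is a pro-$p$ group, since it acts trivially on $F/F_2$. Let $I_w$ be the subgroup acting trivially on $F/F_{w+1}$. If $\sigma\in I_w$, then $\sigma-1$ maps $\ga^j$ into $\ga^{j+w}$, and so
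\begin{equation}\label{eqn:shift}
\sigma(g)g^{-1}\in F_{j+w}\qquad\text{for all } g\in F_j .
\end{equation}

\begin{lem}\label{lem:Ihara}
The group $I$ has a finite generating set $\bigcup_{w\ge2}S_w$ with $S_w\subseteq I_w$ and
\[
\#S_w\le\min\{e_\Q(w),\ 4\cdot(4/3)^w\},
\]
such that $\iota\sigma\iota=\sigma^{-1}$ whenever $\sigma\in S_w$ and $w$ is odd.
\end{lem}
\begin{proof}
By \eqref{eqn:action} we have $I=I_2$. The group $I_w/I_{w+1}$ embeds equivariantly in $\Hom(F/F_2,F_{w+1}/F_{w+2})$, on which $G_\Q$ acts through $\omega^w$. By Lemma~\ref{lem:gens}, it remains to show that $\dim I_w/I_{w+1}\le4\cdot(4/3)^w$.

Let $F^{(j)}$ be the lower central series of $F$, and let $\tilde I$ be the image of $I$ in $\Aut(F/F^{(w+2)})$. Since $F^{(w+2)}\subseteq F_{w+2}$, the group $I_w/I_{w+1}$ is a subquotient of $\tilde I$. Now $\tilde I$ has a normal series whose factors are $1+p\Z_p$ and free $\Z_p$-modules
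\[
\fg_j\subseteq\Hom(F/F^{(2)},F^{(j+1)}/F^{(j+2)}),\qquad 1\le j\le w .
\]
By a theorem of Hain and Matsumoto \cite{HM} (see also \cite{DG}), Ihara's graded Lie algebra $\bigoplus_{j\ge1}\fg_j\otimes\Q_p$ is generated by one element in each odd degree $\ge3$. So the rank of $\fg_j$ is at most the number of compositions of $j$ into odd parts $\ge3$. This number is at most $(4/3)^j$ by induction, because $(3/4)^3+(3/4)^5+\cdots=27/28$. Hence every closed subgroup of $\tilde I$ is generated by at most $1+\sum_{j=1}^w(4/3)^j\le4\cdot(4/3)^w$ elements.
\end{proof}

The second bound in Lemma~\ref{lem:Ihara} is uniform in $p$. It spares us from having to control the torsion in $K_{2w-2}(\Z)$ as $w$ grows.

\section{Proof of Theorem~\ref{thm:tower}}\label{sec:tower}

We regard $C$ as a cover of $\PP^1$ through $T=X^p$. It corresponds to the subgroup $F_2$ of $F$. For $W\ge1$, let $\tilde C_W\to\PP^1$ be the cover over $\overline\Q$ with group $F/F_{W+1}$. Theorem~\ref{thm:tower} is contained in the following proposition.

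\begin{prop}\label{prop:tower}
Let $p$ be large, let $P\in C(K)$ and let $\theta\ge1$. There is a geometrically connected unramified Galois cover $C'\to C$ over $L$, of degree at least $p^\theta$, in which $O$ and $P$ split completely. Over $\overline\Q$ it is a subcover of $\tilde C_W\to C$, where
\[
W\ll\log(2+\theta)
\]
with an absolute implied constant.
\end{prop}
\begin{proof}
Let $\Pi$ be the pro-$p$ geometric fundamental group of $C$ based at $O$. It is the quotient of $F_2$ by $3p$ relators, one for each point above $T=0,1,\infty$. These are $p$-th powers in $F$, so they lie in $F_p$. The tangential base point has the $G_\Q$-invariant lift $(T^{1/p},(1-T)^{1/p})$, which is centred at $O$. Hence $F_2\to\Pi$ is $G_\Q$-equivariant.

\smallskip
\noindent\textbf{Step 1: making $O$ split.} Let $\Pi_0$ be the largest quotient of $\Pi$ on which $I$ and $\iota$ act trivially. These generate the image of $G_{\Q(\zeta)^+}$, so $G_\Q$ still acts on $\Pi_0$. We claim that $\Pi_0$ is the quotient of $\Pi$ by the following relators, with $\cB$ and $S_w$ as in Lemmas~\ref{lem:basis} and~\ref{lem:Ihara}:
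\begin{enumerate}
\item[(A)] the elements $b\in\cB$ of odd weight;
\item[(B)] $\sigma(b)b^{-1}$, for $\sigma\in S_w$ with $w$ odd and $b\in\cB$ of odd weight;
\item[(C)] $\sigma(b)b^{-1}$, for $\sigma\in S_w$ with $w$ even and all $b\in\cB$.
\end{enumerate}
All of these are trivial in $\Pi_0$; for (A) this is because $\iota(b)=b^{-1}$ and $p$ is odd. Conversely, let $\pi$ be the projection from $F_2$ to the quotient they define. We must show that $\pi\circ\iota=\pi$ and that $\pi\circ\sigma=\pi$ for each generator $\sigma$ of $I$. The first holds by (A), and the second holds by (C) when $w$ is even.

Let $\sigma\in S_w$ with $w$ odd. Consider the basis $\sigma(\cB)$ of $F_2$. The involution $\sigma\iota\sigma^{-1}$ fixes $\sigma(b)$ if $b$ has even weight and inverts it otherwise. In the second case $\pi(\sigma(b))=1$ by (A) and (B). So $\pi$ is invariant under $\sigma\iota\sigma^{-1}$, and therefore under $\sigma\iota\sigma^{-1}\iota=\sigma^2$. As $\sigma$ lies in the closed subgroup generated by $\sigma^2$, the claim follows.

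\smallskip
\noindent\textbf{Step 2: making $P$ split.} The point $O$ identifies the geometrically pro-$p$ fundamental group of $C_K$ with $\Pi\rtimes G_K$. The point $P$ gives a second section, and so a cocycle $\xi:G_K\to\Pi_0$. Its restriction to $G_L$ is a homomorphism, whose image we call $H$. This homomorphism is unramified outside $p$, by the specialization theorem for the fundamental group, since $C$ is smooth and proper over $\Z[1/p]$. For $g\in G_K$ and $\sigma\in G_L$ we have
\[
\xi(g\sigma g^{-1})=\xi(g)\cdot g(\xi(\sigma))\cdot\xi(g)^{-1}.
\]
Let $H_1=H$, and for $w\ge2$ let $H_w$ be the intersection of $H$ with the image of $F_w$. The formula shows that the extension cut out by $\xi|_{G_L}$ is Galois over $K$, and that $G_K$ acts on $H_w/H_{w+1}$ through $\omega^w$. If $w$ is odd, then $F_w$ and $F_{w+1}$ have the same image in $\Pi_0$ for $w\ge3$, because $\iota$ acts on $F_w/F_{w+1}$ as $-1$. Thus $H_w=H_{w+1}$ for all odd $w$. By Lemma~\ref{lem:gens}, the quotient $\Pi_1$ of $\Pi_0$ by the normal closure of $H$ is obtained by adding
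\begin{enumerate}
\item[(D)] for each even $w\ge2$, at most $e_K(w)$ relators lying in $F_w$.
\end{enumerate}

\smallskip
\noindent\textbf{Step 3: counting.} We evaluate the expression in Theorem~\ref{thm:GS} for this presentation of $\Pi_1$, at $t=2/3$. The weights of the relators are bounded below by Lemma~\ref{lem:basis}(ii) and \eqref{eqn:shift}. We have
\[
\sum_{\substack{w\ge2\\ w\text{ even}}}(w-1)t^w=\frac{52}{25},\qquad
\sum_{\substack{w\ge3\\ w\text{ odd}}}(w-1)t^w=\frac{48}{25},\qquad
\sum_{\substack{w\ge3\\ w\text{ odd}}}t^w=\frac{8}{15},
\]
and $\sum g_wt^w\le\sum2wt^w=12$. Choose an absolute constant $w_0$, and a constant $w_1$ depending on $K$, such that
\[
12\sum_{w>w_0}4\cdot(8/9)^w<\frac1{250},\qquad
\sum_{\substack{w>w_1\\ w\text{ even}}}t^w\log Z_w<\frac1{250}.
\]
The first sum bounds the contribution of the relators (B) and (C) with $w>w_0$. The second bounds that of the relators (D) with $w>w_1$. For large $p$, Lemma~\ref{lem:cohom} shows that there are no relators (C) with $w\le w_0$, that there are no relators (D) with $w\le w_1$, and that $\#S_w\le1$ for odd $w\le w_0$. The relators (A) cancel the generators of odd weight. So the expression is at most
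\[
1-\frac{52}{25}+\frac{8}{15}\cdot\frac{48}{25}+\frac2{250}+O(pt^p)
=-\frac{6}{125}+O(pt^p).
\]
The error term accounts for the $3p$ relators of $\Pi$ and for the weights $w\ge p$ in Lemma~\ref{lem:basis}(iii). For large $p$ the expression is therefore less than $-1/25$.

\smallskip
\noindent\textbf{Step 4: finite quotients.} For $W\ge1$, let $\Gamma_W$ be the quotient of $\Pi_1$ by the image of $F_{W+1}$. It is finite, say of order $p^k$. We obtain it from $\Pi_1$ in two stages. First we kill the basis elements of weight greater than $W$, leaving a group $\Pi_2$ with at most $2W^2$ generators. By inflation--restriction, the kernel of $\Pi_2\to\Gamma_W$ is normally generated by at most
\[
\dim H^1(\Pi_2,\F_p)+\dim H^2(\Gamma_W,\F_p)\le2W^2+k^2
\]
elements, and these can be lifted to $F_{W+1}$. Here we used that a group of order $p^k$ has a power-commutator presentation with $k(k+1)/2$ relations. Since $\Gamma_W$ is finite, Theorem~\ref{thm:GS} gives
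\[
\sum_{w>W}2wt^w+(2W^2+k^2)t^W\ge\frac1{25}.
\]
Hence $W\ll\log(2+k)$, and in particular the orders of the groups $\Gamma_W$ are unbounded. Take the least $W$ with $\#\Gamma_W\ge p^\theta$. As $\Gamma_1$ is trivial, we have $W\ge2$, and the bound for $W-1$ gives $W\ll\log(2+\theta)$.

Finally, $G_L$ acts trivially on $\Gamma_W$, so the projection $\Pi\to\Gamma_W$ extends to a homomorphism $\Pi\rtimes G_L\to\Gamma_W$ that kills the section of $O$. By Step 2 it also kills the section of $P$. It defines the required cover.
\end{proof}

\section{An inequality for split points}\label{sec:hodge}

Let $E$ be a smooth projective curve over $L$, and let $v$ be a place of $L$. By a \emph{disc} we mean an analytic open subset of $E$ over $\C_v$, together with an isomorphism $z$ onto $\{|z|_v<1\}$. Its Green function is
\[
g(Q,Q')=
\begin{cases}
-\log|z(Q)-z(Q')|_v & \text{if $v$ is finite},\\[2pt]
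-\log|z(Q)-z(Q')|+\log|1-\overline{z(Q)}z(Q')| & \text{if $v$ is infinite}.
\end{cases}
\]
If a local parameter $s_Q$ at $Q$ has been chosen, we put
\[
g(Q,Q)=\lim_{Q'\to Q}\bigl(g(Q,Q')+\log|s_Q(Q')|_v\bigr).
\]
For example, on the disc $|s_Q|_v<r$ we have $g(Q,Q)=\log r$. On a disjoint union of discs, we set $g(Q,Q')=0$ when $Q$ and $Q'$ lie in different discs.

Let $\langle\ ,\ \rangle_v$ be N\'eron's local pairing on divisors of degree zero, normalized by $\langle D,\operatorname{div}f\rangle_v=-\log|f(D)|_v$. It extends to divisors with common support by means of the local parameters. If the divisors and the parameters are defined over $L$, then $\sum_vn_v\langle D,D\rangle_v$ is a negative multiple of the N\'eron--Tate height of $D$; see \cite{Gross}. Thus
\begin{equation}\label{eqn:hodge}
\sum_vn_v\langle D,D\rangle_v\le0 ,
\end{equation}
and this remains true for divisors with real coefficients. This is the form of the Hodge index theorem that we need.

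\begin{lem}\label{lem:local}
Suppose $E$ is geometrically connected of positive genus. Let $D=\sum m_QQ$ have degree zero and be supported in a finite disjoint union of discs, with Green function $g$. Then
\[
\langle D,D\rangle_v\ge\sum_{Q,Q'}m_Qm_{Q'}\,g(Q,Q').
\]
\end{lem}
\begin{proof}
Let $v$ be finite. The discs are disjoint from the minimal skeleton of $E$, and we may add their boundary points to a semistable vertex set \cite{BPR}. So, after a finite extension of $L_v$, there is a regular model on which each disc is the residue class of a smooth point of the special fibre. Normalize intersection numbers according to $|\cdot|_v$. The right-hand side is then $\overline D^2$, where $\overline D$ is the closure of $D$ and self-intersections are computed with the parameters $s_Q$. The left-hand side is $(\overline D+V)^2$, where $V$ is a vertical divisor such that $\overline D+V$ is orthogonal to all vertical divisors. This equals $\overline D^2-V^2$, and $V^2\le0$.

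Let $v$ be infinite. By shrinking the discs and passing to the limit, we may assume that they have smooth boundaries and disjoint closures. Let $G$ be harmonic away from $D$, with singularity $-m_Q\log|s_Q|$ at each $Q$. Let $G_0=\sum m_Qg(Q,\cdot)$, extended by zero outside the discs. Then $u=G-G_0$ is continuous and piecewise smooth, and the difference of the two sides is $u(D)=\sum m_Qu(Q)$. Green's formula gives $\int\nabla u\cdot\nabla G=2\pi u(D)$. It also gives $\int\nabla u\cdot\nabla G_0=0$, since $u$ is harmonic in each disc and $G_0$ vanishes on the boundaries. Hence $2\pi u(D)=\int|\nabla u|^2\ge0$.
\end{proof}

\begin{prop}\label{prop:hodge}
Let $E'\to E$ be a cover of degree $N$ over $L$, with $E'$ geometrically connected of positive genus. Let $P,O\in E(L)$ be distinct points that split completely, with local parameters defined over $L$. For each place $v$ let $\Omega_v$ be a disc, or a disjoint union of two discs, that contains $P$ and $O$ and over which the cover is trivial. Let $g_v$ be its Green function. Suppose that $g_v(P,P)$, $g_v(O,O)$ and $g_v(P,O)$ vanish for almost all $v$, and that the positive numbers $\alpha,\beta,\mu,\nu$ satisfy the following conditions.
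\begin{enumerate}
\item[(i)] $\sum n_vg_v(P,P)\ge-\alpha$, \ $\sum n_vg_v(O,O)\ge-\beta$ \ and \ $\sum n_vg_v(P,O)=\mu$.
\item[(ii)] For finite $v\nmid p$, the number $g_v(P,O)$ depends only on the prime $\fq$ of $K$ below $v$. It is either $0$ or at least $-\nu\log|\varpi|_v$, where $\varpi$ is a uniformizer at $\fq$.
\end{enumerate}
Then, for any $\Lambda\ge p\,(\mu/N+\alpha\beta/\mu)$,
\[
\mu\le12\,d\Lambda\exp(2d\Lambda/\nu).
\]
\end{prop}
\begin{proof}
Let $P_1,\dots,P_N$ and $O_1,\dots,O_N$ be the points above $P$ and $O$, with the pulled-back parameters. Put $m_v=n_vg_v(P,O)\ge0$. If $m_v>0$, then $P$ and $O$ lie in the same disc, and each disc above it contains exactly one $P_i$ and one $O_j$. This defines a permutation matrix $A_v$. Put $A=\sum_vm_vA_v$.

Let $\mathbf r,\mathbf s\in\R^N$ have coordinate sum zero, and let $D=\sum r_iP_i+\sum s_jO_j$. Apply Lemma~\ref{lem:local} to the preimages of the sets $\Omega_v$. Together with \eqref{eqn:hodge} this gives
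\[
0\ge-\alpha\|\mathbf r\|^2-\beta\|\mathbf s\|^2+2\,\mathbf r^{\mathsf T}A\,\mathbf s .
\]
All row and column sums of $A$ equal $\mu$. So $A$ preserves the vectors with coordinate sum zero, and by the inequality it has norm at most $\sqrt{\alpha\beta}$ on them. The sum of the squares of the entries of $A$ is therefore at most $\mu^2+N\alpha\beta$. It is at least $N\sum m_v^2$, because the matrices $m_vA_v$ have non-negative entries. Hence
\[
\sum_vm_v^2\le\mu^2/N+\alpha\beta .
\]

For a place $u$ of $K$ put $\mu_u=\sum_{v\mid u}m_v$. Fewer than $p$ places of $L$ lie above $u$, so the Cauchy--Schwarz inequality gives $\sum_u\mu_u^2\le\Lambda\mu$. The places with $\mu_u>2\Lambda$ therefore contribute at most $\mu/2$ to the sum $\sum_u\mu_u=\mu$. It follows that $\mu\le4\Lambda M$, where $M$ is the number of places with $0<\mu_u\le2\Lambda$. At most $2d$ of these lie above $p$ or $\infty$. Any other is a prime $\fq$ with $(\nu/d)\log\Norm(\fq)\le2\Lambda$, by (ii). Thus $M\le2d+d\exp(2d\Lambda/\nu)$, and the proposition follows.
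\end{proof}

To apply the proposition we need discs over which our covers are trivial. For a finite place $v$ put $\varepsilon_v=|p|_v^{p/(p-1)}$. Note that $\varepsilon_v=1$ unless $v\mid p$.

\begin{lem}\label{lem:radius}
Let $v$ be finite. The following hold over $\C_v$.
\begin{enumerate}
\item[(a)] An unramified Galois cover of an open disc of radius $r$, whose group is an elementary abelian $p$-group, is trivial over any concentric open disc of radius at most $\varepsilon_vr$.
\item[(b)] For $\lambda\ne0,1$, the cover $\tilde C_W\to\PP^1$ is trivial over the disc
\[
|T-\lambda|_v<\varepsilon_v^W\min\{|\lambda|_v,|1-\lambda|_v\}.
\]
\item[(c)] Each connected component of $\tilde C_W$ over the disc $|T|_v<\varepsilon_v^W$ is totally ramified at $T=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Over a closed disc $|z|_v\le r'<r$, a $\Z/p\Z$-cover is obtained by extracting a $p$-th root of a unit $f$ with $f(0)=1$. Such a unit satisfies $|f(z)-1|_v\le|z|_v/r'$, and the binomial series for $f^{1/p}$ converges where $|f-1|_v<\varepsilon_v$. This proves (a). Part (b) follows by applying (a) to the $W$ layers $F_w/F_{w+1}$ in turn.

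For (c), let $\rho$ be the monodromy homomorphism of the cover over $0<|T|_v<1$. Let $\kappa$ be the $\Z_p$-valued Kummer character defined by the $p$-power roots of $T$. Choose an element of inertia at $0$ on which $\kappa=1$, and let $\gamma$ be its image under $\rho$. We show by induction on $w\le W$ that $\rho\equiv\gamma^\kappa\pmod{F_{w+1}}$ over $0<|T|_v<\varepsilon_v^w$. For $w=0$ there is nothing to prove. If the statement holds for $w-1$, then $\rho\gamma^{-\kappa}$ modulo $F_{w+1}$ takes values in the central subgroup $F_w/F_{w+1}$, and so it is a homomorphism. It kills inertia at $0$. It thus defines an unramified cover of the full disc $|T|_v<\varepsilon_v^{w-1}$, to which (a) applies. For $w=W$ we conclude that the monodromy group is the inertia group $\langle\gamma\rangle$.
\end{proof}

\section{Proof of Theorem~\ref{thm:height}}\label{sec:height}

We prove a bound that improves when $x$ is a perfect power.

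\begin{prop}\label{prop:height}
Let $p$ be large, and let $x,y\in K^\times$ satisfy $x^p+y^p=1$. Suppose that $x$ is a $\tau$-th power in $K$, where $\tau\ge1$, and that $h(y)=p^\theta$ with $\theta\ge1$. Then
\[
\theta\ll_d\Bigl(1+\frac{p^2}{\tau}\Bigr)\log(2+\theta).
\]
\end{prop}
\begin{proof}
Write $P=(x,y)$, $\lambda=x^p$ and $h=h(y)$. Let $C'\to C$ and $W$ be given by Proposition~\ref{prop:tower}, so that the degree $N$ is at least $h$. We have $W\log p\ll\log h$ and $h\ge p$. As $p$ is large, it follows that
\begin{equation}\label{eqn:small}
W\log p\le h/8 .
\end{equation}
Take $X$ as local parameter at $O$, and $T-\lambda$ at $P$. Put $r_v=\min\{|\lambda|_v,|1-\lambda|_v\}$. For $0<R\le1$, with $R\le\varepsilon_v$ if $v$ is finite, let $U_v(R)$ be the disc in $C$ defined by $|X|_v^p<R$ and $Y=(1-X^p)^{1/p}$, where the root is given by the binomial series. It is the component through $O$ of the preimage of $|T|_v<R$.

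\smallskip
\noindent\textbf{Finite places.} Put $R_v=\varepsilon_v^W$. The cover $C'\to C$ is unramified, so by Lemma~\ref{lem:radius}(c) it is trivial over $U_v(R_v)$.

If $P\in U_v(R_v)$, let $\Omega_v=U_v(R_v)$. Then
\[
p\,g_v(P,O)=\log(R_v/|\lambda|_v),\qquad
g_v(P,P)=\log\bigl(R_v^{1/p}\,|px^{p-1}|_v\bigr)\ge\log|p\lambda|_v .
\]
Otherwise, let $\Omega_v$ be the union of $U_v(R_v)$ and the component through $P$ of the preimage of $|T-\lambda|_v<R_vr_v$. By Lemma~\ref{lem:radius}(b), this component is a disc with coordinate $T$, over which $C'$ is trivial. As $|T|_v$ is constant on it, it could meet $U_v(R_v)$ only by being contained in it. So the two discs are disjoint.

In both cases,
\begin{gather*}
p\,g_v(O,O)=\log R_v,\qquad g_v(P,P)\ge\log(R_vr_v),\\
p\,g_v(P,O)\ge\log^+\frac1{|1-y|_v}+\log R_v .
\end{gather*}
The last inequality needs proof only when $|1-y|_v<R_v$. In that case $|\lambda|_v\le|1-y|_v$ and $|1-y|_v<|1-\zeta|_v$. So $P\in U_v(R_v)$, and the inequality follows.

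\smallskip
\noindent\textbf{Infinite places.} Here $C'$ is trivial over every disc. If $|\lambda|_v<1/2$, let $\Omega_v=U_v(1)$. This contains $P$, because $y$ is real. Then
\[
p\,g_v(P,O)=-\log|\lambda|_v,\qquad
g_v(P,P)=\log\bigl(p\,|x|_v^{p-1}(1-|x|_v^2)\bigr)\ge\log|\lambda|_v ,
\]
since $1-4^{-1/p}\ge1/p$. If $|\lambda|_v\ge1/2$, let $\Omega_v$ be the union of $U_v(1/4)$ and the disc through $P$ above $|T-\lambda|_v<r_v/2$. These are disjoint. In both cases,
\begin{gather*}
p\,g_v(O,O)\ge-\log4,\qquad g_v(P,P)\ge\log(r_v/2),\\
p\,g_v(P,O)\ge\log^+\frac1{|1-y|_v}-\log3p .
\end{gather*}
For the last inequality, note that $|1-y|_v<1/(3p)$ implies $|\lambda|_v\le\frac32p\,|1-y|_v<1/2$.

\smallskip
\noindent\textbf{Summation.} We have
\[
\sum_{v\text{ finite}}n_v\log R_v\ge-2W\log p,\qquad
\sum_vn_v\log r_v\ge-h(\lambda)-h(1-\lambda)\ge-2ph-\log2 .
\]
By \eqref{eqn:small}, condition (i) of Proposition~\ref{prop:hodge} holds with
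\[
\alpha=3ph,\qquad\beta=\frac{3W\log p}{p}.
\]
Moreover $p\mu\ge h(1-y)-2W\log p-\log3p\ge h/2$. On the other hand $g_v(P,O)\le\log^+(1/|x|_v)$ for all $v$, so $\mu\le h(x)\le2h$. For finite $v\nmid p$, the number $g_v(P,O)$ equals $-\log|x|_v$ if $|1-y|_v<1$, and is zero otherwise. So condition (ii) holds with $\nu=\tau$.

We now have $\mu/N\le2$ and $\alpha\beta/\mu\le18pW\log p$, and we may take $\Lambda=20p^2W\log p$. Proposition~\ref{prop:hodge} gives
\[
p^\theta=h\le2p\mu\le24\,dp\Lambda\exp(2d\Lambda/\tau).
\]
Taking logarithms to base $p$, we obtain $\theta\ll_d(1+p^2/\tau)W$. Since $W\ll\log(2+\theta)$, this proves the proposition.
\end{proof}

To prove Theorem~\ref{thm:height}, we may assume that $xy\ne0$ and, by symmetry, that $h(y)\ge h(x)$. We may also assume that $h(y)=p^\theta$ with $\theta\ge1$. With $\tau=1$, the proposition gives $\theta\ll_dp^2\log(2+\theta)$. Hence $\theta\ll_dp^2\log p$, as required. \qed

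\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $p$ be large and let $n=p\tau$ with $\tau\ge p^2$. Suppose that $a^n+b^n=1$ with $a,b\in K^\times$. Put
\[
x=a^\tau,\qquad y=b^\tau,\qquad\lambda=x^p=1-y^p,\qquad h=h(y).
\]

\begin{lem}\label{lem:range}
We have $n/(2d)\le h\le p^J$, where $J\ge1$ is an integer depending only on $d$.
\end{lem}
\begin{proof}
The upper bound follows from Proposition~\ref{prop:height}, since $p^2/\tau\le1$.

As $p>d$, the number $2$ is not a $p$-th power in $K$. So $b\ne\pm1$, and $h(b)$ is bounded below by a positive constant depending on $d$. At a real place we have $|1-y|\ge\bigl|1-|b|\bigr|$. If no prime $\fq$ of $K$ had $\ord_\fq(1-y)>0$, it would follow that
\[
\tau h(b)-\log2\le h(1-y)\le h(1-b)+h(1+b)\le2h(b)+\log4 ,
\]
which is false for large $\tau$. So there is such a prime $\fq$, and $\ord_\fq(1-y^p)=n\ord_\fq(a)\ge n$. Since $p$ is odd and unramified in $K$, we have $\ord_\fq(1-y)\ge n-1$. Hence $h(1-y)\ge(n-1)(\log2)/d$, which gives the lower bound.
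\end{proof}

Now that $h$ is polynomial in $p$, an abelian cover has large enough degree for Proposition~\ref{prop:hodge}. We take it over the $Y$-line, where the relevant intersection multiplicities are $p$ times as large as on $C$. For $w=2,4,\dots,2J$ let
\[
f_w(Y)=\prod_{k=1}^{p-1}\left(\frac{Y-\zeta^k}{1-\zeta^k}\right)^{k^{w-1}},
\]
and let $E'\to\PP^1$ be the cover over $L$ obtained by adjoining $p$-th roots of these $J$ functions. As $p$ is large, the vectors $(k^{w-1})_k$ are linearly independent modulo $p$, and each has coordinate sum divisible by $p$. So $E'$ is geometrically connected of degree $N=p^J\ge h$, and it is branched exactly at $\zeta,\dots,\zeta^{p-1}$. In particular it has positive genus.

\begin{lem}\label{lem:split}
The points $Y=1$ and $Y=y$ split completely in $E'$.
\end{lem}
\begin{proof}
We have $f_w(1)=1$, so it remains to show that $f_w(y)$ is a $p$-th power in $L$.

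Let $\fq\nmid p$ be a prime of $L$. If $\ord_\fq(y)<0$, then $\ord_\fq f_w(y)=\ord_\fq(y)\sum_kk^{w-1}$. Otherwise, at most one of the numbers $y-\zeta^k$ with $0\le k<p$ is a non-unit at $\fq$, and its valuation is $\ord_\fq(1-y^p)=p\ord_\fq(x)$. In either case $p$ divides $\ord_\fq f_w(y)$. So $L(f_w(y)^{1/p})/L$ is unramified outside $p$.

The automorphism $\zeta\mapsto\zeta^s$ of $L/K$ raises the class of $f_w(y)$ in $L^\times/(L^\times)^p$ to the power $s^{1-w}$. By Kummer theory the extension is Galois over $K$, and $G_K$ acts on its Galois group over $L$ through $\omega^w$. But $e_K(w)=0$ for large $p$, by Lemma~\ref{lem:cohom}(b). So the extension is trivial.
\end{proof}

We apply Proposition~\ref{prop:hodge} to $E'\to\PP^1$, where now $O$ is the point $Y=1$ and $P$ is the point $Y=y$. The local parameters are $Y-1$ and $Y-y$. The sets $\Omega_v$ are chosen as follows.
\begin{itemize}
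\item Let $v\nmid p$ be finite. Take the disc $|Y-1|_v<1$. If it does not contain $y$, add the disc $|Y-y|_v<\min\{1,|\lambda|_v\}$. Neither contains a branch point, so the cover is trivial over both by Lemma~\ref{lem:radius}(a).
\item Let $v\mid p$. Take the disc $|Y-1|_v<p^{-2}$. If it does not contain $y$, add the disc $|Y-y|_v<p^{-2}$. As $p$ is unramified in $K$, both $1$ and $y$ are at distance at least $p^{-1/(p-1)}$ from the branch points. So Lemma~\ref{lem:radius}(a) applies again.
\item Let $v$ be infinite. If $|1-y|_v<1/p$, take the disc $|Y-1|_v<2/p$. Otherwise take the two discs of radius $1/(2p)$ centred at $1$ and $y$. The centres are real, and the branch points are at distance at least $\sin(\pi/p)\ge2/p$ from the real line.
\end{itemize}
Summing over $v$, we find
\begin{gather*}
\sum_vn_vg_v(O,O)\ge-4\log p,\qquad
\sum_vn_vg_v(P,P)\ge-h(\lambda)-4\log p,\\
h(1-y)-3\log p\le\mu\le h(1-y).
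\end{gather*}
By Lemma~\ref{lem:range} we have $h\ge p^3/(2d)$. So $h/2\le\mu\le2h$, and condition (i) holds with $\alpha=2ph$ and $\beta=4\log p$. If $v\nmid p$ is finite and $g_v(P,O)\ne0$, then
\[
g_v(P,O)=-\log|1-y|_v=-\log|1-y^p|_v=-n\log|a|_v .
\]
So condition (ii) holds with $\nu=n$.

We have $\mu/N\le2$ and $\alpha\beta/\mu\le16p\log p$, and we may take $\Lambda=18p^2\log p$. Since $n\ge p^3$ and $p$ is large, $2d\Lambda/n\le1$. Proposition~\ref{prop:hodge} now gives
\[
\frac{p^3}{2d}\le h\le2\mu\ll_dp^2\log p .
\]
This is false for large $p$, and Theorem~\ref{thm:main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Alpoge} L.\ Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{BPR} M.\ Baker, S.\ Payne and J.\ Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp.\ Math.\ \textbf{605} (2013), 93--121.

\bibitem{Bost} J.-B.\ Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{32} (1999), 241--312.

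\bibitem{DG} P.\ Deligne and A.\ B.\ Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{38} (2005), 1--56.

\bibitem{DR} P.\ Deligne and K.\ Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent.\ Math.\ \textbf{59} (1980), 227--286.

\bibitem{Ershov} M.\ Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat.\ J.\ Algebra Comput.\ \textbf{22} (2012), 1230001.

\bibitem{Filaseta} M.\ Filaseta, \emph{An application of Faltings' results to Fermat's last theorem}, C.\ R.\ Math.\ Rep.\ Acad.\ Sci.\ Canada \textbf{6} (1984), 31--32.

\bibitem{FK} N.\ Freitas and A.\ Kraus, \emph{Asymptotic Fermat over almost all real quadratic fields}, arXiv:2612.28053.

\bibitem{FKS} N.\ Freitas, A.\ Kraus and S.\ Siksek, \emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv.\ Math.\ \textbf{363} (2020), 106964.

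\bibitem{FS} N.\ Freitas and S.\ Siksek, \emph{The asymptotic Fermat's last theorem for five-sixths of real quadratic fields}, Compos.\ Math.\ \textbf{151} (2015), 1395--1415.

\bibitem{FKV} G.\ Frey, E.\ Kani and H.\ V\"olklein, \emph{Curves with infinite $K$-rational geometric fundamental group}, in \emph{Aspects of Galois Theory}, London Math.\ Soc.\ Lecture Note Ser.\ \textbf{256} (1999), 85--118.

\bibitem{Granville} A.\ Granville, \emph{The set of exponents, for which Fermat's last theorem is true, has density one}, C.\ R.\ Math.\ Rep.\ Acad.\ Sci.\ Canada \textbf{7} (1985), 55--60.

\bibitem{Gross} B.\ H.\ Gross, \emph{Local heights on curves}, in G.\ Cornell and J.\ H.\ Silverman (eds), \emph{Arithmetic Geometry}, Springer, 1986, 327--339.

\bibitem{HM} R.\ Hain and M.\ Matsumoto, \emph{Weighted completion of Galois groups and Galois actions on the fundamental group of $\PP^1-\{0,1,\infty\}$}, Compositio Math.\ \textbf{139} (2003), 119--167.

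\bibitem{HB} D.\ R.\ Heath-Brown, \emph{Fermat's last theorem for ``almost all'' exponents}, Bull.\ London Math.\ Soc.\ \textbf{17} (1985), 15--16.

\bibitem{Ihara} Y.\ Ihara, \emph{Braids, Galois groups, and some arithmetic functions}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 99--120.

\bibitem{Kim} M.\ Kim, \emph{The motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ and the theorem of Siegel}, Invent.\ Math.\ \textbf{161} (2005), 629--656.

\bibitem{Soule} C.\ Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent.\ Math.\ \textbf{55} (1979), 251--295.

\bibitem{Soule2} C.\ Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J.\ Reine Angew.\ Math.\ \textbf{517} (1999), 209--221.

\bibitem{WilesIw} A.\ Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann.\ of Math.\ \textbf{131} (1990), 493--540.

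\bibitem{Wiles} A.\ Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann.\ of Math.\ \textbf{141} (1995), 443--551.

\bibitem{Witt} E.\ Witt, \emph{Die Unterringe der freien Lieschen Ringe}, Math.\ Z.\ \textbf{64} (1956), 195--216.

\end{thebibliography}
\end{document}
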